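\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\m}{{\mathfrak m}}
\newcommand{\p}{{\mathfrak p}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\bs}{\operatorname{bs}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\RG}{{\rm R}\Gamma}

\begin{document}

\title{The converse of the Brian\c{c}on-Skoda theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 13B22; Secondary 13A30, 13H10, 14B05}

\begin{abstract}
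We give a formula for the optimal exponent in the Brian\c{c}on-Skoda
theorem, valid for Cohen-Macaulay local domains of any characteristic.
It shows that such a ring satisfies the theorem exactly when it is
pseudo-rational. Without the Cohen-Macaulay assumption this converse
fails, over the complex numbers and in every dimension at least three.
\end{abstract}

\maketitle

\section{Introduction}

This paper decides to what extent the Brian\c{c}on-Skoda theorem
characterizes rational singularities, and computes the optimal exponent
for Cohen-Macaulay rings in which the theorem fails. Write
$\overline{I}$ for the integral closure of an ideal $I$. We say that a
Noetherian ring {\it satisfies} (BS) if
\[
\overline{I^{n+\ell-1}} \subset I^n
\]
for all $n,\ell \geq 1$ and every ideal $I$ generated by $\ell$
elements. This property was established for rings of convergent power
series by Brian\c{c}on and Skoda, for regular rings by Lipman and
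Sathaye, and for excellent $F$-rational rings by Aberbach and Huneke
(\cite{BS}, \cite{LS}, \cite{AH}). Lipman and Teissier proved the
containment for pseudo-rational local rings with the dimension in place
of $\ell$, and recently Ma, McDonald, R.G. and Schwede showed that
pseudo-rational rings satisfy (BS) itself (\cite{LT}, \cite{MMRS}).
Converses were known for restricted classes of singularities in
characteristic zero (\cite{Sh}, \cite{Li}), and Li has asked whether
(BS) characterizes weakly rational singularities (\cite{Li}).

For an arbitrary excellent reduced local ring $R$, Huneke proved that
some integer $\beta$ satisfies $\overline{I^{n+\beta-1}} \subset I^n$
for all $I$ and $n$ (\cite[4.13]{Hu}). The least such $\beta$ is the
{\it Brian\c{c}on-Skoda number} $\bs(R)$. The problem of describing it
through other invariants of $R$ is raised in \cite[4.14]{Hu}, \cite{HV}
and \cite{ASS}. There are upper bounds, and Sznajdman found the exact
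value for irreducible plane curves (\cite{Sz}).

Our answer involves two integers attached to a divisorial valuation $v$
of $R$. The {\it discrepancy} $\kappa(v)$ is the least order along $v$
of an element of the canonical module of $R$, and $\rho(v)$ is the least
value of $v$ on an ideal that has $v$ among its Rees valuations. The
main theorem reads as follows:

\smallskip

Let $(R,\m)$ be an excellent Cohen-Macaulay local domain of dimension
$d>0$ with infinite residue field and with a canonical module. Then
\[
\bs(R)=d+\max_v \left\{ 0,\
\left\lceil \frac{-\kappa(v)}{\rho(v)} \right\rceil \right\},
\]
where $v$ runs through the divisorial valuations centered at $\m$. If
$v$ runs through all divisorial valuations, the maximum is the least
$s \geq 0$ such that $\overline{I^{n+\ell-1+s}} \subset I^n$ for all
$n,\ell$ and all $\ell$-generated ideals $I$. In particular $R$
satisfies (BS) if and only if $R$ is pseudo-rational.

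\smallskip

A few comments on the hypotheses are in order. There is no restriction
on the characteristic or on the singular locus, and resolution of
singularities is not used. The two ranges for $v$ do give different
numbers: there are normal hypersurfaces with $\bs(R)=d$ whose
singularities are not rational. If $R$ is not Cohen-Macaulay we obtain
lower bounds only, and we do not determine $\bs(R)$. These bounds still
yield the second of the implications
\[
\text{pseudo-rational} \ \Longrightarrow \ \text{(BS)}
\ \Longrightarrow \ \text{weakly rational}.
\]
All three conditions agree for Cohen-Macaulay rings and in dimension at
most two. We show that neither implication can be reversed in any
dimension $d \geq 3$, even for isolated singularities over $\CC$. For
the second one this is the elementary Example~\ref{segre}; it answers
Li's question in the negative, and it is incompatible with the assertion
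in \cite{Li} that normal weakly rational singularities satisfy (BS). For
the first one we prove in Theorem~\ref{counter} that certain cones of
depth two satisfy (BS) for all ideals.

The proof of the main theorem, Theorem~\ref{main}, rests on the method
by which Polini and Ulrich computed the core of an ideal (\cite{PU}).
They dualize the finite extension of extended Rees algebras given by a
reduction $J \subset I$, and so recognize the colon ideals $J^{n+i}:I^n$
as graded components of a canonical module that does not depend on $J$.
Containments are then checked in dimension one. We apply this method to
the integral closures of the powers of a parameter ideal. A
Brian\c{c}on-Skoda containment says that one of the colon ideals is the
unit ideal, and the one-dimensional rings in which this is checked are
now the Rees valuation rings. The outcome is
Proposition~\ref{colon}, which turns such containments into inequalities
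for valuations and, in the Cohen-Macaulay case, back again. For ideals
that are not generated by parameters we add a twisted form of the
argument of \cite{MMRS}. The cones of Theorem~\ref{counter} are built
from a ruled surface of Serre, on which a nonzero class in $H^1(\cO)$
dies as soon as one allows poles along any horizontal curve.

Conductors and canonical modules of blowups have served to prove
Brian\c{c}on-Skoda theorems since \cite{LS} and \cite{LT}. Their
relation to the core was also found by Hyry and Smith (\cite{HyS}), and
Shibata has used the core to detect rational singularities (\cite{Sh}).

\section*{Preliminaries}

Unless stated otherwise, $(R,\m,k)$ is an excellent local domain of
dimension $d>0$ with infinite residue field and with a dualizing complex
$D$. These assumptions pass to $R_\p$ for every prime $\p \neq 0$. We
write $K$ for the quotient field, and we normalize $D$ so that its
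lowest cohomology is the canonical module $\omega=H^{-d}(D)$. We put
$I^n=R$ for $n \leq 0$. A {\it parameter ideal} is an $\m$-primary ideal
generated by $d$ elements. Every $\m$-primary ideal has a parameter
ideal as a reduction.

A valuation $v \colon K^* \twoheadrightarrow \ZZ$ is {\it divisorial} if
its valuation ring $V$ is a localization of a finitely generated
$R$-subalgebra of $K$. Let $\p \neq 0$ be its center on $R$ and let $h$
be the height of $\p$. By the dimension formula, the residue field of
$V$ has transcendence degree $h-1$ over $k(\p)$. Hence there are
elements $f_1,\ldots,f_h \in \p$ of the same value such that the
residues of $f_1/f_h,\ldots,f_{h-1}/f_h$ are algebraically independent
over $k(\p)$. We define $\rho(v)$ to be the least value that occurs in
this way. Lemma~\ref{rho} reconciles this with the description in the
introduction.

We use the following facts about Rees valuations
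(\cite[Chapters 9 and 10]{SH}). For an ideal $0 \neq I \subset \m$ the
ring $B=\bigoplus_{n \in \ZZ}\overline{I^n}t^n$ is finite over
$R[It,t^{-1}]$. The local rings of
$Y=\Proj (\bigoplus_{n \geq 0}\overline{I^n}t^n)$ at the generic points
of the divisor defined by $I\cO_Y$ are discrete valuation rings $V$.
Their valuations are the {\it Rees valuations} of $I$. They are
divisorial, and they do not change if $I$ is replaced by a reduction or
a power. They correspond to the minimal primes $P$ of $t^{-1}B$, and
$B_P$ is the localization of $V[xt,(xt)^{-1}]$ at the extension of the
maximal ideal of $V$, where $x \in I$ is any element with $v(x)=v(I)$.

Let $S$ be an $R$-subalgebra of $K(t)$, essentially of finite type, with
quotient field $K$ or $K(t)$, and let $f \colon \Spec S \to \Spec R$ be
the structure map. We write $\omega_S$ for the lowest nonzero cohomology
of $f^!D$. It is a submodule of $\omega \otimes_R K$ or of
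$\omega \otimes_R K(t)$, where in the second case we use $dt/t$ as the
basis of $\Omega_{K(t)/K}$. Duality theory (\cite{Ha1}) provides three
rules:
\begin{enumerate}
\item[(i)] The formation of $\omega_S$ commutes with localization, and
$\omega_S$ is the intersection of its localizations at the primes of
height one.
\item[(ii)] If $S \subset S'$ is finite and birational, then
$\omega_{S'}=\omega_S:S'$.
\item[(iii)] If $S \subset K$ and $\tau \in K^*t$, then
$\omega_{S[\tau,\tau^{-1}]}=\omega_S[\tau,\tau^{-1}]$.
\end{enumerate}
The last rule holds because $d\tau/\tau=dt/t$ over $K$. By (i) we also
have a sheaf $\omega_Y$ on every integral scheme $Y$ that is birational
and of finite type over $R$.

For a divisorial valuation $v$ the module $\omega_V$ is free of rank
one. We define the order $v(\theta)$ of $\theta \in \omega \otimes_R K$
by $\theta V=\m_V^{v(\theta)}\omega_V$, and we set
\[
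\kappa(v)=\min\{v(\theta) \mid \theta \in \omega\}.
\]
If $R$ is normal and Gorenstein, this is the usual discrepancy. Neither
$\kappa(v)$ nor $\rho(v)$ changes when $R$ is localized at the center of
$v$. We call $R$ {\it weakly rational} if it is normal and
$\kappa(v) \geq 0$ for all $v$; equivalently, $R$ is normal and
$\Gamma(Y,\omega_Y)=\omega$ for every normal $Y$ that is proper and
birational over $R$. The ring is {\it pseudo-rational} if in addition it
is Cohen-Macaulay. Regular local rings are pseudo-rational
(\cite[Section 4]{LT}), so weak rationality can be tested on a
resolution if one exists. In characteristic zero, pseudo-rational
singularities are the same as rational ones.

\section{The canonical module}

In this section $J=(x_1,\ldots,x_d)$ is a parameter ideal and
\[
A=R[Jt,t^{-1}] \subset B=\bigoplus_{n \in \ZZ}\overline{J^n}t^n.
\]
The canonical module of $A$ is well known if $R$ is Cohen-Macaulay. We
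need to know that one inclusion survives in general.

\begin{proposition}\label{canonical}
One has $\omega A\, t^{d-1} \subset \omega_A$, and equality holds if $R$
is Cohen-Macaulay.
\end{proposition}

\begin{proof}
Map $Q=R[T_1,\ldots,T_d,u]$ onto $A$ by $T_i \mapsto x_it$ and
$u \mapsto t^{-1}$. The elements $g_i=uT_i-x_i$ lie in the kernel; let
${\mathbb K}$ be their Koszul complex. Write $(-)^\dagger$ for the
functor $\RHom_Q(-,D \otimes_R Q\,[d+1])$. Then
$\omega_A=H^{-d-1}(A^\dagger)$, and the self-duality of ${\mathbb K}$
gives ${\mathbb K}^\dagger \cong D \otimes_R {\mathbb K}\,[1]$.

Let ${\mathbb M}$ be the kernel of the augmentation
${\mathbb K} \to A$. The augmentation becomes a quasi-isomorphism when
$u$ is inverted. So the homology of ${\mathbb M}$ is annihilated by a
power of $u$, as well as by the $g_i$, and hence by a power of $(\m,u)$.
On finite modules over $k[T]=Q/(\m,u)$ the functor $(-)^\dagger$ agrees
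with $\RHom_{k[T]}(-,k[T][d])$. As ${\mathbb M}$ lies in cohomological
degrees $\leq 0$, we conclude that ${\mathbb M}^\dagger$ lies in degrees
$\geq -d$. The triangle
$A^\dagger \to {\mathbb K}^\dagger \to {\mathbb M}^\dagger$ now shows
that
\[
\omega_A \cong H^{-d-1}({\mathbb K}^\dagger)
= H^{-d}(D \otimes_R {\mathbb K}).
\]
Therefore the natural maps
$\omega[d] \to D \to D \otimes_R {\mathbb K}$ induce an $R$-linear map
$\gamma \colon \omega \to \omega_A$.

To compute $\gamma$ we may invert $u$. Then $g_1,\ldots,g_d$ is a
regular sequence defining $R[u,u^{-1}]$, and its Jacobian determinant
with respect to $T_1,\ldots,T_d$ is $u^d$. Thus, up to sign,
$\gamma(\theta)$ is $\theta u^{-d}du=-\theta t^{d-1}dt/t$. This proves
the inclusion. If $R$ is Cohen-Macaulay, then $D=\omega[d]$ and
$H^{-d}(D \otimes_R {\mathbb K})=\omega \otimes_R Q/(g_1,\ldots,g_d)$ is
generated by the image of $\gamma$, which gives equality.
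\end{proof}

Following \cite[2.1]{PU} we now compute $\omega_B$ as a colon. We
compare the result with a second computation, carried out in dimension
one.

\begin{proposition}\label{colon}
For $i \in \ZZ$ let $W_i$ be the module of all $\theta \in \omega$ such
that $v(\theta) \geq i\,v(J)$ for every Rees valuation $v$ of $J$. Then
$\omega_B=\bigoplus_i W_it^i$, and
\[
\bigcap_{n \in \ZZ} \left( J^{n+i}\omega :_\omega \overline{J^n} \right)
\subset W_{i+d-1}.
\]
Equality holds if $R$ is Cohen-Macaulay.
\end{proposition}

\begin{proof}
Inverting $t^{-1}$ turns $B$ into $R[t,t^{-1}]$. So (i) and (iii) give
\[
\omega_B=\omega[t,t^{-1}] \cap \bigcap_P (\omega_B)_P,
\]
where $P$ runs through the minimal primes of $t^{-1}B$. Let $v$ be the
Rees valuation corresponding to $P$, choose $x \in J$ with $v(x)=v(J)$,
and put $\tau=xt$. Again by (i) and (iii), $(\omega_B)_P=\omega_VB_P$.
An element $\sum \theta_it^i=\sum \theta_ix^{-i}\tau^i$ of
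$\omega[t,t^{-1}]$ belongs to this module if and only if
$\theta_ix^{-i} \in \omega_V$ for all $i$, that is,
$v(\theta_i) \geq i\,v(J)$. This proves the first assertion.

On the other hand, (ii) and Proposition~\ref{canonical} show that
\[
\omega_B=\omega_A:B \supset (\omega A\, t^{d-1}):B,
\]
with equality if $R$ is Cohen-Macaulay. For $\theta \in \omega$, the
element $\theta t^{i+d-1}$ lies in the right hand side exactly when
$\theta\,\overline{J^n} \subset J^{n+i}\omega$ for every $n$.
\end{proof}

\begin{remark}
Suppose that $R$ is Cohen-Macaulay. Then
$J^{j+1}\omega:_\omega J=J^j\omega$ for all $j$. Hence the modules
$J^{n+i}\omega:_\omega\overline{J^n}$ decrease as $n$ grows, and they
are constant from the point on where
$\overline{J^{n+1}}=J\,\overline{J^n}$. If $R$ is Gorenstein of residue
characteristic zero and $I=\overline{J}$ is a normal ideal, the stable
value for $i=1$ is the core of $I$, by \cite[4.5]{PU}.
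\end{remark}

\section{The case of parameter ideals}

We can now say which elements repair a given Brian\c{c}on-Skoda
containment for a parameter ideal.

\begin{theorem}\label{parameter}
Let $J$ be a parameter ideal, let $b$ be an integer, and let $c \in R$.
Consider the conditions:
\begin{enumerate}
\item[{\rm (a)}] $c\,\overline{J^{n+b}} \subset J^n$ for every
$n \geq 1$;
\item[{\rm (b)}] $v(c)+\kappa(v) \geq (d-1-b)\,v(J)$ for every Rees
valuation $v$ of $J$.
\end{enumerate}
Then {\rm (a)} implies {\rm (b)}, and the two are equivalent if $R$ is
Cohen-Macaulay.
\end{theorem}

\begin{proof}
Condition (b) says that $c\,\omega \subset W_{d-1-b}$. The containment
in (a) is trivial for $n \leq 0$, so (a) gives
$c\,\omega \subset J^{n-b}\omega:_\omega\overline{J^n}$ for every
$n \in \ZZ$. Now (b) follows from Proposition~\ref{colon} with $i=-b$.

If $R$ is Cohen-Macaulay and (b) holds, the same proposition yields
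$c\,\overline{J^{n+b}}\,\omega \subset J^n\omega$. It remains to note
that $J^n\omega:_R\omega=J^n$. Indeed, $\omega/J\omega$ is a faithful
$R/J$-module, and hence
${\rm gr}_J(\omega)=(\omega/J\omega)[T_1,\ldots,T_d]$ is a faithful
module over ${\rm gr}_J(R)=(R/J)[T_1,\ldots,T_d]$.
\end{proof}

Let $b(J)$ denote the least integer $b$ such that
$\overline{J^{n+b}} \subset J^n$ for every $n \geq 1$. Taking $c=1$ we
obtain:

\begin{corollary}\label{exponent}
For every parameter ideal $J$,
\[
b(J) \geq d-1+\max_v \left\lceil \frac{-\kappa(v)}{v(J)} \right\rceil,
\]
where $v$ runs through the Rees valuations of $J$. If $R$ is
Cohen-Macaulay then equality holds, and $b(J)$ depends only on
$\overline{J}$.
\end{corollary}

The next lemma allows us to test each valuation with a suitable
parameter ideal.

\begin{lemma}\label{rho}
Let $v$ be a divisorial valuation.
\begin{enumerate}
\item[{\rm (a)}] If $v$ is a Rees valuation of an ideal $I$, then
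$v(I) \geq \rho(v)$.
\item[{\rm (b)}] If $v$ is centered at $\m$, then $v$ is a Rees
valuation of a parameter ideal $J$ with $v(J)=\rho(v)$.
\end{enumerate}
\end{lemma}

\begin{proof}
To prove (a), let $\p$ be the center of $v$, let $h$ be its height, and
choose $x \in I$ with $v(x)=v(I)$. The ring $V$ is a localization of a
finite extension of $R[I/x]$. Thus its residue field is algebraic over
the field generated by $k(\p)$ and the residues of the elements $f/x$
with $f \in I$. We can therefore select $h-1$ such elements with
algebraically independent residues. Their numerators have value $v(x)$,
and so $\rho(v) \leq v(x)$.

As for (b), let $f_1,\ldots,f_d$ be elements of value $\rho(v)$ as in
the definition of $\rho(v)$. The ideal
$I=(f_1,\ldots,f_d)+\m^{\rho(v)}$ is $\m$-primary and $v(I)=\rho(v)$.
The center of $v$ on $Y=\Proj(\bigoplus_{n \geq 0}\overline{I^n}t^n)$
lies in the closed fiber. Its residue field contains the residues of the
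$f_i/f_d$, so it has transcendence degree at least $d-1$ over $k$. Since
the closed fiber has dimension $d-1$, the center is one of its generic
points. The local ring there is a discrete valuation ring dominated by
$V$, and hence equals $V$. Thus $v$ is a Rees valuation of $I$, and we
take $J$ to be a parameter ideal that is a reduction of $I$.
\end{proof}

\section{The proof of the main theorem}

To treat arbitrary ideals we use the following complex, whose role in
Brian\c{c}on-Skoda theorems was discovered in \cite{MMRS}.

\begin{lemma}\label{complex}
Let $I=(f_1,\ldots,f_\ell)$ be a nonzero ideal and let $n \geq 1$. Let
$Y$ be an integral scheme, birational over $R$, on which $I\cO_Y$ is
invertible, and write $\cO_Y(j)=(I\cO_Y)^j$ for $j \in \ZZ$. There is a
complex
\[
{\mathbb F} \colon \quad 0 \to R^{\beta_\ell} \to \cdots \to
R^{\beta_1} \to R
\]
with $H_0({\mathbb F})=R/I^n$, given by matrices with entries in $I$,
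such that the sheaves
\[
{\mathcal F}_0=\cO_Y(n+\ell-1), \qquad
{\mathcal F}_j=\cO_Y(\ell-j)^{\beta_j} \quad (1 \leq j \leq \ell)
\]
form an exact subcomplex ${\mathcal F}$ of
${\mathbb F} \otimes_R \cO_Y$. Moreover ${\mathcal F}$ is the pullback
of an exact complex of vector bundles under the morphism
$Y \to \PP^{\ell-1}_\ZZ$ given by $f_1,\ldots,f_\ell$.
\end{lemma}

\begin{proof}
Let $P=\ZZ[T_1,\ldots,T_\ell]$. The Eagon-Northcott complex resolves
$P/(T_1,\ldots,T_\ell)^n$ by the modules $P$ and
$P(-n-j+1)^{\beta_j}$, $1 \leq j \leq \ell$. Substituting $f_i$ for
$T_i$ gives ${\mathbb F}$. The associated complex of vector bundles on
$\PP^{\ell-1}_\ZZ$ is exact, and it remains exact when we twist it by
$\cO(n+\ell-1)$ and pull it back to $Y$. The result is ${\mathcal F}$.
\end{proof}

For $s=0$ the proof of the next theorem is essentially the argument of
\cite{MMRS}.

\begin{theorem}\label{submain}
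Assume that $R$ is Cohen-Macaulay. Let $0 \neq I \subset \m$ be an ideal
generated by $\ell$ elements and let $s \geq 0$. If
$\kappa(v)+s\,v(I) \geq 0$ for every Rees valuation $v$ of $I$, then
$\overline{I^{n+\ell-1+s}} \subset I^n$ for every $n \geq 1$.
\end{theorem}

\begin{proof}
Let $\pi \colon Y=\Proj(\bigoplus_{j \geq 0}\overline{I^j}t^j) \to
\Spec R$. We claim that $\omega \subset \Gamma(Y,\omega_Y(-s))$. By (i)
this can be checked at the points of codimension one. Outside $V(I)$ the
map $\pi$ is an isomorphism, and at the remaining points the claim is
our hypothesis.

Since $R$ is Cohen-Macaulay, $D=\omega[d]$. As $\omega_Y$ is the lowest
cohomology sheaf of $\pi^!D$, the claim and Grothendieck duality give a
morphism
\[
D \longrightarrow \RG(Y,\pi^!D \otimes \cO_Y(-s))
\cong \RHom_R(\RG(Y,\cO_Y(s)),D).
\]
Dualizing into $D$ we obtain $\psi \colon \RG(Y,\cO_Y(s)) \to R$. After
tensoring with $K$ this is the identity of $K$. Therefore $H^0(\psi)$
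sends every section of $\cO_Y(s)$, regarded as an element of $K$, to
itself.

Now let $z \in \overline{I^{n+\ell-1+s}}$, and take ${\mathbb F}$ and
${\mathcal F}$ from Lemma~\ref{complex}. Then $z$ is a section of
${\mathcal F}_0(s)$. Since ${\mathcal F}(s)$ is an exact subcomplex of
${\mathbb F} \otimes_R \cO_Y(s)$, the class of $z$ vanishes in
\[
{\mathbb H}^0(Y,{\mathbb F} \otimes_R \cO_Y(s))
=H^0({\mathbb F} \otimes_R \RG(Y,\cO_Y(s))).
\]
Applying ${\mathbb F} \otimes \psi$, we see that $z$ vanishes in
$H_0({\mathbb F})=R/I^n$.
\end{proof}

The main theorem follows by combining the two sets of estimates.

\begin{theorem}\label{main}
Let $(R,\m)$ be an excellent local domain of dimension $d>0$ with
infinite residue field and with a dualizing complex. For an integer
$s \geq 0$ consider the conditions:
\begin{enumerate}
\item[{\rm (a)}] $\overline{I^{n+d-1+s}} \subset I^n$ for all
$n \geq 1$ and all ideals $I$;
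\item[{\rm (a$'$)}] $\kappa(v)+s\rho(v) \geq 0$ for all divisorial
valuations $v$ centered at $\m$;
\item[{\rm (b)}] $\overline{I^{n+\ell-1+s}} \subset I^n$ for all
$n,\ell \geq 1$ and all $\ell$-generated ideals $I$;
\item[{\rm (b$'$)}] $\kappa(v)+s\rho(v) \geq 0$ for all divisorial
valuations $v$.
\end{enumerate}
Then {\rm (a)} implies {\rm (a$'$)} and {\rm (b)} implies {\rm (b$'$)}.
If $R$ is Cohen-Macaulay, both implications are equivalences. Moreover,
with $v$ running through the divisorial valuations centered at $\m$,
\[
\bs(R) \geq d+\max_v \left\{ 0,\
\left\lceil \frac{-\kappa(v)}{\rho(v)} \right\rceil \right\},
\]
and equality holds if $R$ is Cohen-Macaulay.
\end{theorem}

\begin{proof}
Assume that the containments in (a) hold for parameter ideals, and let
$v$ be centered at $\m$. Choose $J$ as in Lemma~\ref{rho}(b).
Theorem~\ref{parameter} with $c=1$ and $b=d-1+s$ gives
$\kappa(v) \geq -s\,v(J)=-s\rho(v)$. Thus (a) implies (a$'$).

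Next assume (b), and let $v$ have center $\p$. Every $\ell$-generated
ideal of $R_\p$ is extended from an $\ell$-generated ideal of $R$, and
integral closure commutes with localization. So (b) holds in $R_\p$, in
particular for the parameter ideals of that ring. The previous
paragraph, applied to $R_\p$, shows that $\kappa(v)+s\rho(v) \geq 0$.

Now let $R$ be Cohen-Macaulay. That (b$'$) implies (b) follows from
Lemma~\ref{rho}(a) and Theorem~\ref{submain}. If (a$'$) holds, then
$b(J) \leq d-1+s$ for every parameter ideal $J$, by Lemma~\ref{rho}(a)
and Corollary~\ref{exponent}. Given an ideal $I \subset \m$ and an
integer $N \geq 1$, let $J$ be a parameter ideal that is a reduction of
$I+\m^N$. Then
\[
\overline{I^{n+d-1+s}} \subset \overline{J^{n+d-1+s}} \subset J^n
\subset I^n+\m^N,
\]
and (a) follows from Krull's intersection theorem.

For the last assertion it remains to see that $\bs(R) \geq d$. Let
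$J=(x_1,\ldots,x_d)$ be a parameter ideal and $v$ one of its Rees
valuations. Then $v$ is also a Rees valuation of
$J'=(x_1^N,\ldots,x_d^N)$, and $v(J')=Nv(J)$. For $N>\kappa(v)$,
Corollary~\ref{exponent} gives $b(J') \geq d-1$, and therefore
$\bs(R) \geq d$.
\end{proof}

The case $s=0$ is the converse of the Brian\c{c}on-Skoda theorem.

\begin{corollary}\label{converse}
Let $R$ be an excellent local ring of positive dimension with infinite
residue field and with a dualizing complex. If $R$ satisfies
{\rm (BS)}, then $R$ is a weakly rational domain. If $R$ is
Cohen-Macaulay or $\dim R \leq 2$, then $R$ satisfies {\rm (BS)} if and
only if $R$ is pseudo-rational.
\end{corollary}

\begin{proof}
By (BS) with $\ell=n=1$, all principal ideals are integrally closed,
including the zero ideal. Hence $R$ is reduced and integrally closed in
its total ring of quotients, so it is a normal domain. In particular $R$
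is Cohen-Macaulay if $\dim R \leq 2$. The assertions now follow by
comparing (b) and (b$'$) in Theorem~\ref{main} for $s=0$.
\end{proof}

We evaluate the formula for curves and for cones.

\begin{example}
Let $d=1$, and let $v_1,\ldots,v_r$ be the valuations of the
normalization $\overline{R}$. Then $\rho(v_i)=v_i(\m)$. From
$R=\omega:\omega$ and (ii) we get
$R:\overline{R}=\omega_{\overline{R}}:\omega\overline{R}$, so
$-\kappa(v_i)$ is the value $c_i$ of the conductor. Therefore
\[
\bs(R)=1+\max_i \left\lceil c_i/v_i(\m) \right\rceil .
\]
For an irreducible plane curve over $\CC$ the conductor exponent is the
Milnor number, and we recover the result of \cite{Sz}.
\end{example}

\begin{example}
Let $R$ be the local ring at the vertex of a standard graded normal
Cohen-Macaulay domain of dimension $d \geq 2$ over an infinite field.
Assume that the associated projective variety is smooth and that the
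$a$-invariant satisfies $a \geq -1$. Then $\bs(R)=d+a+1$.

Indeed, the blowup $X$ of $\m$ is regular, with a prime exceptional
divisor $E$, and a homogeneous element of $\omega$ of degree $j$ has
order $j-1$ along $E$. So the valuation of $E$ has $\kappa=-a-1$ and
$\rho=1$. Since $\omega \subset \Gamma(X,\omega_X((a+1)E))$ and $X$ is
regular, every $v$ centered at $\m$ satisfies
$\kappa(v) \geq -(a+1)v(\m) \geq -(a+1)\rho(v)$.
\end{example}

If $R$ is normal and Gorenstein, Theorem~\ref{main} says that
$\bs(R)=d$ exactly when the minimal log discrepancy at the closed point
is at least $1$. This condition is weaker than rationality, so the
converse fails for the theorem in the form proved by Lipman and
Teissier:

\begin{example}
Let $d \geq 3$ and
$R=\CC[[x,y,z,w_1,\ldots,w_{d-2}]]/(x^3+y^3+z^3)$. This normal
hypersurface ring has $\bs(R)=d$, but it does not satisfy (BS) and its
singularity is not rational.

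Indeed, $z^2$ lies in $\overline{(x,y)^2}$ but not in $(x,y)$, which
proves the last two claims. The blowup $X$ of $(x,y,z)$ is regular, and
$\omega\cO_X=\omega_X(E)$ for its exceptional divisor $E$. Let $v$ be
centered at $\m$ and let $\kappa_X(v)$ be its discrepancy over $X$. The
divisors $E$ and $\{w_1=0\}$ are regular and meet transversally, hence
$\kappa_X(v)+1 \geq v(E)+v(w_1)$. Therefore
$\kappa(v)=\kappa_X(v)-v(E) \geq v(w_1)-1 \geq 0$, and
Theorem~\ref{main} gives $\bs(R)=d$.
\end{example}

\section{Rings that are not Cohen-Macaulay}

In this section we work over $\CC$ and fix $d \geq 3$. We first show
that weak rationality does not imply (BS), and that it does not even
bound the Brian\c{c}on-Skoda number.

\begin{example}\label{segre}
For $e \geq 3$ let $S=\CC[x,y,z]/(x^e+y^e+z^e)$, and let $R$ be the
local ring at the vertex of the Segre product of $S$ and
$\CC[w_0,\ldots,w_{d-2}]$. Then $R$ is a weakly rational isolated
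singularity of dimension $d$, but $R$ does not satisfy (BS) and
$\bs(R) \geq e$.

Indeed, the Segre product is the section ring of ${\mathcal L}=\cO(1,1)$
on the smooth variety $Z=\Proj S \times \PP^{d-2}$, so it is normal. Its
canonical module is
$\bigoplus_{j \in \ZZ}H^0(Z,\omega_Z \otimes {\mathcal L}^j)$, and the
summands with $j \geq 1$ make up the canonical forms on the blowup of
the vertex, which is a resolution. The summands with $j \leq 0$ vanish
because of the factor $\PP^{d-2}$. Thus $R$ is weakly rational. Now let
$I=(xw_0,yw_0)$. The element $zw_0$ is integral over $I$. However
$(zw_0)^{e-1} \notin I$, as one sees by setting $w_0=1$ and noting that
$z^{e-1} \notin (x,y)S$. Hence $\overline{I^{e-1}} \not\subset I$. The
same holds in the analytic local ring and in the completion.
\end{example}

To obtain rings that do satisfy (BS), we replace the product of a curve
and a line by a surface due to Serre (see \cite[VI.3.2]{Ha2}). Let $C$
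be an elliptic curve, let
\[
0 \to \cO_C \to {\mathcal E} \to \cO_C \to 0
\]
be a nonsplit extension, and let
$p \colon \Sigma=\PP({\mathcal E}) \to C$, so that
$p_*\cO_\Sigma(m)={\rm Sym}^m{\mathcal E}$ for $m \geq 0$. This bundle
is an iterated extension of copies of $\cO_C$. In characteristic zero it
has a one-dimensional space of global sections, by a theorem of Atiyah
(\cite[Theorems 5 and 9]{At}).

Put $Z=\Sigma \times \PP^{d-3}$; the second factor is to be ignored if
$d=3$. Every line bundle on $Z$ has the form
$(\cO_\Sigma(m) \otimes p^*{\mathcal M}) \boxtimes \cO(r)$ for a line
bundle ${\mathcal M}$ on $C$. If it is the bundle of a divisor $G$, we
write $m(G)=m$. We fix a line bundle ${\mathcal M}_0$ of positive degree
on $C$ and consider the ample line bundle
\[
{\mathcal L}=(\cO_\Sigma(1) \otimes p^*{\mathcal M}_0) \boxtimes \cO(1).
\]

\begin{lemma}\label{serre}
Let $G \geq 0$ be a divisor on $Z$.
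\begin{enumerate}
\item[{\rm (a)}] $H^1(C,\cO_C) \cong H^1(Z,\cO_Z)$, and
$H^i(Z,\cO_Z)=0$ for $i \geq 2$.
\item[{\rm (b)}] $H^i(Z,\cO_Z(G) \otimes {\mathcal L}^j)=0$ for all
$i,j>0$.
\item[{\rm (c)}] If $m(G)>0$, then $G$ maps onto $C$ and the natural map
$H^1(Z,\cO_Z) \to H^1(Z,\cO_Z(G))$ is zero.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is clear. Write
$\cO_Z(G)=(\cO_\Sigma(m) \otimes p^*{\mathcal M}) \boxtimes \cO(r)$. As
this bundle has a nonzero section, we have $m \geq 0$ and $r \geq 0$,
and either $\deg {\mathcal M}>0$ or ${\mathcal M} \cong \cO_C$. A line
bundle of positive degree on $C$ has no higher cohomology, so neither
has its tensor product with a symmetric power of ${\mathcal E}$. Now (b)
follows from the K\"unneth formula.

We turn to (c). A divisor that does not map onto $C$ is a sum of fibers
and has $m=0$. For the second assertion it suffices, again by the
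K\"unneth formula, to show that every section $g$ of
$\cO_\Sigma(m) \otimes p^*{\mathcal M}$ induces the zero map
\[
H^1(\Sigma,\cO_\Sigma) \longrightarrow
H^1(\Sigma,\cO_\Sigma(m) \otimes p^*{\mathcal M}).
\]
If $\deg {\mathcal M}>0$, the target vanishes. Otherwise
${\mathcal M} \cong \cO_C$, and by Atiyah's theorem $g$ is a scalar
multiple of the $m$-th power of the section of $\cO_\Sigma(1)$ given by
$\cO_C \to {\mathcal E}$. As $m>0$, our map then factors through
$H^1(C,\cO_C) \to H^1(C,{\mathcal E})$. The latter is zero because the
class of the extension spans $H^1(C,\cO_C)$.
\end{proof}

From now on $R$ is the completion of
$\bigoplus_{j \geq 0}H^0(Z,{\mathcal L}^j)$ at its homogeneous maximal
ideal. It is a normal domain of dimension $d$ with an isolated
singularity. The total space of ${\mathcal L}^{-1}$ gives, by base
change, a projective resolution $X \to \Spec R$. Its reduced closed
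fiber is a divisor $E \cong Z$. The bundle $\cO_X(-E)$ is ample,
restricts to ${\mathcal L}$ on $E$, and contains $\m\cO_X$.

\begin{lemma}\label{restrict}
Let $G \geq 0$ be a divisor on $X$ that does not contain $E$. For $i>0$
one has $H^i(X,\cO_X(G-E))=0$, and restriction gives an isomorphism
$H^i(X,\cO_X(G)) \cong H^i(E,\cO_E(G))$.
\end{lemma}

\begin{proof}
By ampleness $H^i(X,\cO_X(G-jE))=0$ for $i>0$ and $j \gg 0$. We descend
to $j=1$ by means of Lemma~\ref{serre}(b) and the exact sequences
\[
0 \to \cO_X(G-(j+1)E) \to \cO_X(G-jE) \to
\cO_E(G) \otimes {\mathcal L}^j \to 0.
\]
The sequence for $j=0$ then yields the isomorphism.
\end{proof}

\begin{theorem}\label{counter}
The ring $R$ satisfies {\rm (BS)} and has depth two. In particular it is
not Cohen-Macaulay, and its singularity is not rational.
\end{theorem}

\begin{proof}
The depth is two because $R$ is normal and $H^2_\m(R)$ contains
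$H^1(Z,\cO_Z) \neq 0$.

Let $0 \neq I=(f_1,\ldots,f_\ell) \subset \m$ and let
$z \in \overline{I^{n+\ell-1}}$. We have to show that $z \in I^n$. For
$\ell=1$ this follows from normality, so we assume $\ell \geq 2$. By
\cite{Hi} there is a sequence $\mu \colon Y \to X$ of blowups with
regular centers such that $I\cO_Y$ is invertible. Then
${\rm R}\mu_*\cO_Y=\cO_X$ and $\Gamma(Y,\cO_Y)=R$. We use the notation
of Lemma~\ref{complex}, and we regard $z$ as a section of
${\mathcal F}_0$.

We first treat the case $\ell \geq 3$. Put
${\mathcal N}=\mu^*\cO_X(-E)$, so that
$\cO_Y(1) \subset {\mathcal N} \subset \cO_Y$. The sheaves
\[
{\mathcal G}_0={\mathcal N}, \qquad
{\mathcal G}_j={\mathcal N}^{\oplus\beta_j} \quad (1 \leq j<\ell),
\qquad {\mathcal G}_\ell=\cO_Y^{\oplus\beta_\ell}
\]
form a complex with ${\mathcal F} \subset {\mathcal G} \subset
{\mathbb F} \otimes_R \cO_Y$. Lemma~\ref{restrict} with $G=0$ shows that
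${\mathcal N}$ has no higher cohomology. Together with
Lemma~\ref{serre}(a) it also shows that $H^{\ell-1}(Y,\cO_Y)=0$, since
$\ell-1 \geq 2$. Thus $H^{j-1}(Y,{\mathcal G}_j)=0$ for all $j \geq 2$,
and consequently
\[
\Gamma(Y,{\mathcal G}_1) \longrightarrow \Gamma(Y,{\mathcal G}_0)
\longrightarrow {\mathbb H}^0(Y,{\mathcal G})
\]
is exact. The image of $z$ in ${\mathbb H}^0(Y,{\mathcal G})$ is zero
because ${\mathcal F}$ is exact. Hence $z$ comes from
$\Gamma(Y,{\mathcal G}_1) \subset R^{\beta_1}$, which means that
$z \in I^n$.

Now let $\ell=2$. The complex ${\mathcal F}$ is the first row of the
commutative diagram with exact rows
\[
\begin{array}{ccccccccc}
0 & \to & \cO_Y^{\oplus n} & \stackrel{\alpha}{\longrightarrow} &
\cO_Y(1)^{\oplus (n+1)} & \longrightarrow & \cO_Y(n+1) & \to & 0 \\
& & \cap & & \cap & & \cap & & \\
0 & \to & \cO_Y(-1)^{\oplus n} & \longrightarrow &
\cO_Y^{\oplus (n+1)} & \longrightarrow & \cO_Y(n) & \to & 0.
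\end{array}
\]
Let $\xi \in H^1(Y,\cO_Y)^{\oplus n}$ be the image of $z$ under the
connecting map of the first row. It suffices to prove that $\xi$ maps to
zero in $H^1(Y,\cO_Y(-1))^{\oplus n}$. For then $z$ lifts to
$R^{n+1}$ in the second row, and so $z \in I^n$.

Since $X$ is regular, we can write
$I\cO_X=\cO_X(-aE-G)\cdot{\mathcal I}$, where $a \geq 1$, the divisor
$G \geq 0$ does not contain $E$, and the ideal sheaf ${\mathcal I}$
defines a subscheme of codimension at least two. We may assume that
$f_1$ has order $a$ along $E$. Then
${\rm div}_X(f_1)=aE+G+\Delta$, where $\Delta \geq 0$ does not contain
$E$. Restricting to $E$ we find that
$\cO_E(G+\Delta) \cong {\mathcal L}^a$, and therefore
\[
m(G|_E)+m(\Delta|_E)=a>0.
\]

Suppose that $m(G|_E)>0$. By Lemmas~\ref{restrict} and~\ref{serre}(c),
the map $H^1(X,\cO_X) \to H^1(X,\cO_X(G))$ is zero. We have
$H^1(Y,\cO_Y)=H^1(X,\cO_X)$ and $\mu^*\cO_X(G) \subset \cO_Y(-1)$. So
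$H^1(Y,\cO_Y) \to H^1(Y,\cO_Y(-1))$ is zero, as required.

Otherwise $m(\Delta|_E)>0$, and we claim that $\xi=0$. Let
$\Delta' \subset Y$ be the zero scheme of $f_1$, regarded as a section
of $\cO_Y(1)$. It is a fiber of the morphism $Y \to \PP^1_\CC$ given by
$f_1,f_2$. The first row of the diagram is pulled back from $\PP^1_\CC$,
so it splits on $\Delta'$. Since $\alpha(\xi)=0$, it follows that
$\xi|_{\Delta'}=0$.

It remains to show that restriction to $\Delta'$ is injective on
$H^1(Y,\cO_Y)$. Near the generic points of $\Delta$ the map $\mu$ is an
isomorphism and ${\mathcal I}$ is trivial, so $\mu(\Delta')$ contains
the support of $\Delta$. By Lemma~\ref{serre}(c), the projective scheme
$\Delta' \cap \mu^{-1}(E)$ therefore maps onto $C$. Choose a smooth
projective curve $\widetilde{C}$ and a morphism
$\widetilde{C} \to \Delta' \cap \mu^{-1}(E)$ such that the induced map
$\widetilde{C} \to C$ is finite. Pullback to $\widetilde{C}$ is the
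composite
\[
H^1(Y,\cO_Y) \cong H^1(E,\cO_E) \cong H^1(C,\cO_C) \longrightarrow
H^1(\widetilde{C},\cO_{\widetilde{C}}),
\]
which is injective because the trace map splits it in characteristic
zero. As this composite factors through $H^1(\Delta',\cO_{\Delta'})$,
the proof is complete.
\end{proof}

\begin{remark}
Property (BS) descends along faithfully flat maps, so
Theorem~\ref{counter} also holds for the algebraic and the analytic
local ring at the vertex. The algebraic local ring is not a direct
summand of the derived direct image of the structure sheaf of a
resolution, since by \cite{Ko} that would make its singularity rational.
Thus (BS) holds beyond the class of birational derived splinters, for
which it is proved in \cite{MMRS}.
\end{remark}

Our last example indicates why a formula like that of
Theorem~\ref{main} will be harder to find for rings that are not
Cohen-Macaulay.

\begin{example}
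Take $d=3$, let $C$ be the Fermat cubic, and let
${\mathcal M}_0=\cO_C(1)$. If we replace ${\mathcal E}$ by the split
extension, the construction above gives the ring of Example~\ref{segre}
with $e=3$. The two graded rings have the same Hilbert function,
$3j(j+1)$ in degree $j \geq 1$. Both are weakly rational isolated
singularities, and in both cases $H^2_\m$ is one-dimensional and
concentrated in degree zero. Yet the first satisfies (BS) and the second
does not.
\end{example}

\begin{thebibliography}{MMRS}

\bibitem[AH]{AH} I.M. Aberbach and C. Huneke, $F$-rational rings and the
integral closures of ideals, Michigan Math. J. {\bf 49} (2001), 3-11.

\bibitem[ASS]{ASS} M. Andersson, H. Samuelsson and J. Sznajdman, On the
Brian\c{c}on-Skoda theorem on a singular variety, Ann. Inst. Fourier
{\bf 60} (2010), 417-432.

\bibitem[At]{At} M.F. Atiyah, Vector bundles over an elliptic curve,
Proc. London Math. Soc. {\bf 7} (1957), 414-452.

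\bibitem[BS]{BS} J. Brian\c{c}on and H. Skoda, Sur la cl\^oture
int\'egrale d'un id\'eal de germes de fonctions holomorphes en un point
de $\CC^n$, C. R. Acad. Sci. Paris S\'er. A {\bf 278} (1974), 949-951.

\bibitem[Ha1]{Ha1} R. Hartshorne, {\it Residues and Duality}, Lecture
Notes in Mathematics {\bf 20}, Springer, Berlin, 1966.

\bibitem[Ha2]{Ha2} R. Hartshorne, {\it Ample Subvarieties of Algebraic
Varieties}, Lecture Notes in Mathematics {\bf 156}, Springer, Berlin,
1970.

\bibitem[Hi]{Hi} H. Hironaka, Resolution of singularities of an
algebraic variety over a field of characteristic zero I, II, Ann. of
Math. {\bf 79} (1964), 109-326.

\bibitem[Hu]{Hu} C. Huneke, Uniform bounds in Noetherian rings, Invent.
Math. {\bf 107} (1992), 203-223.

\bibitem[HyS]{HyS} E. Hyry and K. Smith, On a non-vanishing conjecture
of Kawamata and the core of an ideal, Amer. J. Math. {\bf 125} (2003),
1349-1410.

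\bibitem[HV]{HV} E. Hyry and O. Villamayor, A Brian\c{c}on-Skoda theorem
for isolated singularities, J. Algebra {\bf 204} (1998), 656-665.

\bibitem[Ko]{Ko} S. Kov\'acs, A characterization of rational
singularities, Duke Math. J. {\bf 102} (2000), 187-191.

\bibitem[Li]{Li} Z. Li, Grauert-Riemenschneider multiplier ideal sheaves
and the (optimal) Brian\c{c}on-Skoda number, arXiv:2104.14047.

\bibitem[LS]{LS} J. Lipman and A. Sathaye, Jacobian ideals and a theorem
of Brian\c{c}on-Skoda, Michigan Math. J. {\bf 28} (1981), 199-222.

\bibitem[LT]{LT} J. Lipman and B. Teissier, Pseudo-rational local rings
and a theorem of Brian\c{c}on-Skoda about integral closures of ideals,
Michigan Math. J. {\bf 28} (1981), 97-116.

\bibitem[MMRS]{MMRS} L. Ma, P.M. McDonald, R. R.G. and K. Schwede, The
Brian\c{c}on-Skoda theorem for pseudo-rational and Du Bois singularities
and uniformity in excellent rings, arXiv:2510.11540.

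\bibitem[PU]{PU} C. Polini and B. Ulrich, A formula for the core of an
ideal, Math. Ann. {\bf 331} (2005), 487-503.

\bibitem[Sh]{Sh} K. Shibata, Rational singularities, $\omega$-multiplier
ideals, and cores of ideals, Michigan Math. J. {\bf 66} (2017), 309-346.

\bibitem[SH]{SH} I. Swanson and C. Huneke, {\it Integral Closure of
Ideals, Rings, and Modules}, London Math. Soc. Lecture Note Series
{\bf 336}, Cambridge University Press, Cambridge, 2006.

\bibitem[Sz]{Sz} J. Sznajdman, The Brian\c{c}on-Skoda number of analytic
irreducible planar curves, Ann. Inst. Fourier {\bf 64} (2014), 177-187.

\end{thebibliography}

\end{document}
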